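\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Tm}{Theorem}[section]
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Cy}[Tm]{Corollary}
\theoremstyle{definition}
\newtheorem{Dn}[Tm]{Definition}
\newtheorem{Rk}[Tm]{Remark}
\def\vp{\varphi}
\def\ve{\varepsilon}
\def\wt{\widetilde}
\def\ov{\overline}
\def\BT{{\mathbb T}}
\def\BZ{{\mathbb Z}}
\def\cU{{\mathcal U}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\title{Direct and inverse problems for discrete Dirac type systems and Szeg\H{o} recurrences in nearly FFT time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Direct and inverse problems for discrete Dirac type systems of length $n$ are solved with accuracy $\ve$ in $O(n\log n\log b)$ operations on $O(b)$-bit numbers. Here $b=\log(n\kappa/\ve)$ and $\kappa$ is a condition number. For polynomially bounded $\kappa$ and $1/\ve$ this gives $O(n\log n\log\log n)$ in place of the $O(n\log^2n)$ of the superfast Schur algorithm. The same bound is obtained for Verblunsky coefficients, for all pivots of a block Toeplitz matrix, and for the $SU(1,1)$ and $SU(2)$ nonlinear Fourier transforms and their inverses.
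\end{abstract}

{\bf MSC2020: 39A12, 47B35, 65T50, 68Q25}

{\it Keywords: Discrete Dirac system, Weyl function, inverse problem, Schur algorithm, block Toeplitz matrix, nonlinear Fourier transform}

\section{Introduction}
We consider the discrete Dirac type system
\begin{equation}\label{sys}
W_{k+1}(\lambda)-W_k(\lambda)=-\frac{i}{\lambda}\,jC_kW_k(\lambda)\quad(0\le k<n),\qquad W_0=I_m,
\end{equation}
where $j$ and $C_k$ are $m\times m$ matrices and an integer $0<p<m$ is fixed. The system is called self-adjoint if
\begin{equation}\label{sa}
j=\diag\{I_{m-p},-I_p\},\qquad C_k>0,\qquad C_kjC_k=j,
\end{equation}
and skew-self-adjoint (see \cite{KaS}) if
\begin{equation}\label{skew}
j=I_m,\qquad C_k=C_k^*=C_k^{-1},\qquad \rank(I_m-C_k)=p.
\end{equation}
For $m=2p$, Fritzsche, Kirstein, Roitberg and Sakhnovich \cite{FKRS} identified system (\ref{sys}), (\ref{sa}) with the block Szeg\H{o} recurrence. They recovered $C_0,\ldots,C_{n-1}$ from $n$ Taylor coefficients of a Weyl function by inverting the sections of a block Toeplitz matrix. When $m=2$, the passage from the potential to the spectral data is the $SU(1,1)$ or $SU(2)$ nonlinear Fourier transform, and the way back is the Schur algorithm. The linearization of these maps is the ordinary Fourier transform. It is therefore natural to ask whether the nonlinear problems can be solved about as quickly as the linear one is solved by the fast Fourier transform (FFT).

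Step by step recovery takes $O(n^2)$ operations. The superfast Schur algorithm of de Hoog \cite{dH} and Ammar and Gragg \cite{AG} takes $O(n\log^2n)$, as does the earlier Toeplitz solver in \cite{BGY}. The same count appears for the fast nonlinear Fourier transforms of Wahls and Poor \cite{WP} and Vaibhav \cite{V}, for the inverse $SU(2)$ transform of Ni, Sarkar, Ying and Lin \cite{NSYL}, which is used in quantum signal processing, and in the recent survey of Alexis and Thiele \cite{AT}. Ni and Ying \cite{NY} proved that logarithmic working precision suffices for the algorithm of \cite{NSYL}. All these methods perform Fourier transforms of total length proportional to $n$ on each of the $\log n$ levels of a recursion. Inserting the new exact Fourier transform of \cite{OAI} gives $O(n(\log n)^{2-10^{-13}})$, and we know of no better published bound. Iterative methods \cite{CN} solve a single well-conditioned Toeplitz system faster, but they do not produce the $n$ coefficients of the recurrence.

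In this paper both problems are solved with accuracy $\ve$ in
\begin{equation}\label{bound}
O(n\log n\log b)\quad\mbox{operations on $O(b)$-bit numbers},\qquad b=\lceil\log_2(n\kappa/\ve)\rceil,
\end{equation}
with all rounding errors taken into account (Theorems \ref{direct} and \ref{inverse}). The number $\kappa$ measures the conditioning of the data. If $\kappa/\ve\le n^{O(1)}$, or even $\kappa/\ve\le\exp((\log n)^{O(1)})$, then (\ref{bound}) is
\[
O(n\log n\log\log n).
\]
The bit complexity is $O(n\log n\cdot b\log b)$, the same as for the radix-two FFT in $b$-bit arithmetic. No conditioning is needed for the skew-self-adjoint direct problem. None is needed for the self-adjoint inverse problem either, if the error is measured on the Weyl function (Corollary \ref{backward}). Applications to Toeplitz matrices, Schur parameters and quantum signal processing are given in Section \ref{Toepl}. Our algorithms are approximate, and we make no claim about exact computation or about practical running times.

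We keep the recursion tree of \cite{dH,AG}. As in \cite{AT}, polynomials are stored by their values at roots of unity. However, we oversample and do not return to the coefficients inside the recursion. The grid is refined or coarsened by a local filter of length $O(b)$, which costs $O(\log b)$ per point instead of $O(\log n)$. The filter is the classical maximally flat one \cite{Dau}, and local interpolation between levels is familiar from multilevel methods for linear oscillatory problems \cite{SC,MB}. The difficulty here is that the filter does not commute with multiplication by the fundamental solution, so a direct estimate loses a power of $\kappa$ on every level. We show that an error, once created, lies in the range of Fourier coefficients where all later filters are almost exact. Hence the loss occurs only once.

\section{Preliminaries}
Constants in $O(\cdot)$ depend on $m$ only. The operator norm of a matrix is denoted by $|\cdot|$ and the unit circle by $\BT$. The coefficient of $z^t$ in a matrix function $F$ is $F[t]$, and we put
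\[
\|F\|=\sum_t|F[t]|,\qquad F^\sharp(z)=F(1/\ov z)^*.
\]
This norm is submultiplicative, and $\|F\|\le(n+1)\max_{\BT}|F|$ for polynomials of degree at most $n$. The support of $F$ is the set of $t$ with $F[t]\ne0$.

\begin{Dn}\label{model}
Let $n\ge2$, $\kappa\ge2$ and $0<\ve\le1/2$ be given, and define $b$ by (\ref{bound}). A family of matrices is \emph{computed in nearly FFT time} if each of them is found with error at most $\ve$ by a deterministic algorithm such that

(a) it reads $O(b)$ bits of each input number and performs $O(n\log n\log b)$ rounded operations $+,-,\times,/,\sqrt{\ \ }$ on fixed point numbers with $O(b)$ bits;

(b) it can also be implemented with $O(n\log n\cdot b\log b)$ bit operations.
\end{Dn}
Replacing $\kappa$ or $1/\ve$ by $(n\kappa/\ve)^{O(1)}$ does not affect this definition. We use two standard facts. First, the FFT of length $N=2^s$ takes $O(N\log N)$ operations, and its error is at most the rounding unit times $N^{O(1)}$ times one plus the size of the input \cite[Ch.~24]{Hi}. (The roots of unity are obtained by halving angles.) Second, two $s$-bit integers can be multiplied in $O(s\log s)$ bit operations \cite{HH}, and the same bound holds for division and square roots \cite{BZ}.

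Put $J=-j$ in the case (\ref{sa}) and $J=I_m$ in the case (\ref{skew}). For an $m\times p$ matrix $g$ with $g^*Jg>0$ let
\[
Q(g)=g(g^*Jg)^{-1}g^*J.
\]
Such projections are called \emph{admissible}. An admissible projection $Q$ is determined by its range, and $JQ$ is Hermitian. Conditions (\ref{sa}) or (\ref{skew}) mean exactly that
\[
jC_k=I_m-2Q_k,\qquad Q_k\ \mbox{is admissible}.
\]
This is clear for (\ref{skew}). For (\ref{sa}), put $P_k=I_m-Q_k$ and note that $C_k=JQ_k-JP_k$. Thus $C_k>0$ says that $J$ is positive on the range of $Q_k$ and negative on the range of $P_k$. Now introduce
\[
z=\frac{\lambda+i}{\lambda-i},\quad B_k(z)=P_k+zQ_k,\quad T_{[s,t)}=B_{t-1}\cdots B_s,\quad T_k=T_{[0,k)}.
\]
Then $W_k(\lambda)=(1-i/\lambda)^kT_k(z)$ and
\begin{equation}\label{Jid}
B_k(\zeta)^*JB_k(z)=J-(1-\ov\zeta z)JQ_k,\qquad T_k^{-1}=JT_k^\sharp J.
\end{equation}
The matrix function $z^nT_n^{-1}$ is the product of the polynomials $zP_k+Q_k$.

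In the self-adjoint case, the \emph{Weyl functions} on the interval are
\begin{equation}\label{weyl}
\vp=uv^{-1},\qquad \col[u,v]=z^nT_n^{-1}\col[\psi,I_p],
\end{equation}
where $\psi$ is holomorphic and contractive in the unit disk. For $m=2p$, the functions $-i(I_p-\vp)(I_p+\vp)^{-1}$ are those of \cite[Section 5]{FKRS}.

\begin{Pn}\label{PnWeyl}
Let (\ref{sa}) hold. Then $v$ in (\ref{weyl}) is invertible in the disk. A function $\vp$, holomorphic at zero, has the same first $n$ Taylor coefficients as the Weyl functions if and only if $T_n\col[\vp,I_p]=O(z^n)$.
\end{Pn}
\begin{proof}
For $|z|\le1$ we have
\begin{equation}\label{expand}
(zP_k+Q_k)^*J(zP_k+Q_k)=J-(1-|z|^2)JP_k\ge J.
\end{equation}
So $zP_k+Q_k$ maps $J$-nonnegative subspaces to such subspaces. It is injective on them, since its kernel is trivial or $J$-negative. Hence $v$ is invertible, and the Weyl functions satisfy the stated relation. Similarly, $T_n(0)=P_{n-1}\cdots P_0$ maps the range of $\col[I_{m-p},0]$ injectively to a $J$-negative subspace. The upper left block of $T_n(0)$ is therefore invertible, and the relation determines $\vp$ modulo $z^n$.
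\end{proof}

In both cases we state the \emph{inverse problem} as follows: given an $m\times p$ polynomial $G$ of degree less than $n$, find admissible $Q_0,\ldots,Q_{n-1}$ such that $T_nG=O(z^n)$. Let $S=S(G)$ be the block matrix of the coefficients of $\ov\zeta^{\,k}z^l$ $(0\le k,l<n)$ in
\[
G(\zeta)^*JG(z)/(1-\ov\zeta z).
\]
Equivalently, $S=\mathcal G^*(I_n\otimes J)\mathcal G$, where $\mathcal G$ is the upper triangular block Toeplitz matrix with first row $G[0],\ldots,G[n-1]$. The norm of such a Toeplitz matrix is at most the supremum over the disk of any holomorphic function with these first coefficients. In particular, in the self-adjoint case,
\begin{equation}\label{Sphi}
S(G)\ge(1-\sup|\vp|^2)I\quad\mbox{if}\quad G=\col[\vp,I_p]+O(z^n).
\end{equation}
Denote by $\Pi(\omega)$ the block row of the first $n$ Taylor coefficients of $G(z)/(1-z/\omega)$.

The next proposition is known. It combines the generalized Schur algorithm \cite{KS} with the transfer matrix function representation of \cite{SaL} and \cite[Theorem 5.3]{FKRS}. We prove it in the form that we need.

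\begin{Pn}\label{Schur}
Let $S>0$. Then the recursion
\begin{equation}\label{rec}
g_k=(T_kG)[k],\qquad d_k=g_k^*Jg_k,\qquad Q_k=Q(g_k)\qquad(0\le k<n)
\end{equation}
is well defined and solves the inverse problem. If $k\le n$ and $\wt T_kG=O(z^k)$ for some admissible $\wt Q_0,\ldots,\wt Q_{k-1}$, then $\wt Q_l=Q_l$ for $l<k$.

Put $\Delta=\diag\{d_k\}$, and let $\Gamma(\omega)$ be the row of the blocks $T_k(\omega)^{-1}g_k$. There is a block upper triangular matrix $\cL$ with diagonal $\Delta$ such that, for $\omega\in\BT$,
\begin{gather}
S=\cL^*\Delta^{-1}\cL,\qquad \Gamma(\omega)=\Pi(\omega)\cL^{-1}\Delta,\label{fact}\\
T_n(\omega)^{-1}=I_m+(\omega^{-1}-1)\Pi(\omega)S^{-1}\Pi(1)^*J,\label{transfer}\\
d_{n-1}^{-1}=E^*S^{-1}E,\qquad g_{n-1}=\Pi(1)S^{-1}Ed_{n-1},\label{last}
\end{gather}
where $E=\col[0,\ldots,0,I_p]$.
\end{Pn}
\begin{proof}
Suppose that $T_k$ is defined and $T_kG=O(z^k)$. Put
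\[
\mathcal S_k(\zeta,z)=\frac{(T_kG)(\zeta)^*J(T_kG)(z)}{1-\ov\zeta z},\qquad \ell_k(z)=g_k^*J(T_kG)(z).
\]
The rows and columns of the coefficient matrix of $\mathcal S_k$ with indices less than $k$ vanish. Its $k$-th row is given by $\ell_k$, and $\ell_k[k]=d_k$. If $d_k>0$, then $P_kg_k=0$ gives $T_{k+1}G=O(z^{k+1})$, and (\ref{Jid}) gives
\[
\mathcal S_{k+1}(\zeta,z)=\mathcal S_k(\zeta,z)-\ell_k(\zeta)^*d_k^{-1}\ell_k(z).
\]
This is a step of block Gaussian elimination. By induction, the $d_k$ are the pivots of $S$, and so they are positive. The first relation in (\ref{fact}) holds with $\cL_{kl}=\ell_k[l]$.

Let $\wt T_kG=O(z^k)$. Since $z\wt B_l^{-1}$ are polynomials, $\wt T_lG=O(z^l)$ for all $l\le k$. If $\wt T_l=T_l$ and $l<k$, it follows that $\wt P_lg_l=0$. As $\rank g_l=p$, we get $\wt Q_l=Q_l$. This proves uniqueness.

Next, put $\Xi_k(z)=T_k(\omega)^{-1}T_k(z)G(z)/(1-z/\omega)$. From $B_k(\omega)^{-1}B_k(z)=I_m-(1-z/\omega)Q_k$ we obtain
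\[
\Xi_{k+1}(z)=\Xi_k(z)-T_k(\omega)^{-1}g_kd_k^{-1}\ell_k(z).
\]
Summing over $k$ and using $\Xi_n=O(z^n)$, we get $\Pi(\omega)=\Gamma(\omega)\Delta^{-1}\cL$. Further,
\[
T_{k+1}(\omega)^{-1}-T_k(\omega)^{-1}=(\omega^{-1}-1)T_k(\omega)^{-1}g_kd_k^{-1}g_k^*J,\qquad T_k(1)=I_m.
\]
Thus $T_n(\omega)^{-1}=I_m+(\omega^{-1}-1)\Gamma(\omega)\Delta^{-1}\Gamma(1)^*J$, which is (\ref{transfer}) in view of (\ref{fact}). Finally, $S^{-1}E=\cL^{-1}E$, and (\ref{last}) follows from (\ref{fact}).
\end{proof}

\section{Auxiliary propositions}
In the first two propositions we assume that
\begin{equation}\label{cond}
\|G\|\le\kappa,\qquad S(G)\ge\kappa^{-1}I.
\end{equation}
Primes mark the quantities (\ref{rec}) for a second polynomial $G'$ of degree less than $n$. Tildes mark the quantities $\wt d_l=\wt g_l^*J\wt g_l$, $\wt Q_l=Q(\wt g_l)$, $\wt B_l$, etc., built from given matrices $\wt g_l$.

\begin{Pn}\label{PnCond}
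There is a constant $c$ such that $\Lambda=(n\kappa)^c$ satisfies $\Lambda\ge200n\kappa$ and has the following properties.

{\rm(i)} If $\|G'-G\|\le\Lambda^{-1}$, then $S(G')>0$ and $|g_k'-g_k|\le\Lambda\|G'-G\|$ for $k<n$.

{\rm(ii)} If $k\le n$ and $|\wt g_l-g_l|\le\Lambda^{-1}$ for all $l<k$, then for these $l$ and for $0\le s\le t\le k$ we have
\[
\wt d_l\ge\Lambda^{-1}I_p,\quad|\wt g_l|\le\Lambda,\quad\|\wt B_l-B_l\|\le\Lambda|\wt g_l-g_l|,\quad\|\wt T_{[s,t)}\|\le\Lambda.
\]
\end{Pn}
\begin{proof}
Formulas (\ref{transfer}) and (\ref{last}) remain valid with any $k\le n$ in place of $n$, if $S$ and $\Pi$ are replaced by their leading sections. We have $\kappa^{-1}I\le S\le\kappa^2I$ and $|\Pi(\omega)|\le\sqrt n\,\kappa$. Together with (\ref{Jid}), this gives
\[
\kappa^{-1}I_p\le d_k\le\kappa^2I_p,\qquad|g_k|\le\sqrt n\,\kappa^4,\qquad|T_k(\omega)^{\pm1}|\le1+2n\kappa^3.
\]
Since $T_{[s,t)}=T_tT_s^{-1}$, all $\|T_{[s,t)}\|$ are bounded by some $\Lambda_0=(n\kappa)^{O(1)}$.

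If $\|G'-G\|\le(8\kappa^2)^{-1}$, then $|S(G')-S(G)|\le3\kappa\|G'-G\|$, and so $S(G')\ge(2\kappa)^{-1}I$. All factors and inverses in (\ref{last}) are then bounded by $(n\kappa)^{O(1)}$. The identity $X^{-1}-Y^{-1}=X^{-1}(Y-X)Y^{-1}$ yields (i).

In (ii), for large $c$ we have $\wt d_l\ge(2\kappa)^{-1}I_p$. The same identity gives $\|\wt B_l-B_l\|\le\Lambda_1|\wt g_l-g_l|$, where $\Lambda_1=(n\kappa)^{O(1)}$ does not depend on $c$. Take $\Lambda\ge2n\Lambda_0\Lambda_1$. Then
\[
\wt T_{[s,t)}=T_{[s,t)}+\sum_{l=s}^{t-1}T_{[l+1,t)}(\wt B_l-B_l)\wt T_{[s,l)}
\]
shows by induction on $t$ that $\|\wt T_{[s,t)}\|\le2\Lambda_0$.
\end{proof}

Small residuals in (\ref{rec}) can be moved into the data. A related construction for the $SU(2)$ case is used in \cite{NY}.

\begin{Pn}\label{PnBack}
Under the assumption of Proposition \ref{PnCond}\,{\rm(ii)}, put $r_l=\wt g_l-(\wt T_lG)[l]$ for $l<k$. There is a polynomial $G'$ of degree less than $n$ such that
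\[
\|G'-G\|\le n\Lambda^2\max_{l<k}|r_l|,\qquad \wt T_kG'=O(z^k),\qquad(\wt T_kG')[k]=(\wt T_kG)[k].
\]
(For $k=0$ the maximum is zero.)
\end{Pn}
\begin{proof}
Let $G^{(l)}$ be the part of $z^{-l}\wt T_lG$ with nonnegative powers of $z$. The factor $z^{-1}\wt B_l$ contains no positive powers, and $\wt P_lG^{(l)}(0)=-\wt P_lr_l$. Therefore
\[
G^{(l+1)}=z^{-1}\big(\wt B_lG^{(l)}-\wt P_lG^{(l)}(0)\big)=z^{-1}\wt B_l\big(G^{(l)}+\wt P_lr_l\big).
\]
By induction,
\[
G':=z^k\wt T_k^{-1}G^{(k)}=G+\sum_{l<k}z^l\wt T_l^{-1}\wt P_lr_l.
\]
Here $z^l\wt T_l^{-1}$ is a polynomial of degree at most $l$. Its norm equals $\|\wt T_l\|\le\Lambda$ by (\ref{Jid}), and $|\wt P_l|\le\|\wt B_l\|\le\Lambda$. All three claims follow.
\end{proof}

We turn to the change of grid. For a power of two $N$, an \emph{$N$-array} $X$ is a matrix function on the $N$-th roots of unity. Its coefficients and norm are
\[
X[t]=\frac1N\sum_{\omega^N=1}X(\omega)\omega^{-t}\quad(t\in\BZ/N\BZ),\qquad\|X\|=\sum_t|X[t]|.
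\]
Arrays are multiplied pointwise, and this norm is again submultiplicative. Also $\max|X|\le\|X\|\le N\max|X|$. The restriction $F|_N$ of a Laurent polynomial $F$ to the grid satisfies $\|F|_N\|\le\|F\|$.

\begin{Pn}\label{filter}
Let $0<\delta<1$ and $\log(1/\delta)=O(b)$. For each power of two $N\ge16$ there are linear maps $\cU$, from $N$-arrays to $2N$-arrays, and $\cD$, from $2N$-arrays to $N$-arrays, with the following properties.

{\rm(a)} $\cU$ and $\cD$ do not increase the norm.

{\rm(b)} If $F$ is supported in $|t|\le2N/5$, then $\|\cU(F|_N)-F|_{2N}\|\le2\delta\|F\|$.

{\rm(c)} For any $N$-array $Z$ there is $F$, supported in $|t|\le3N/5$, such that $\|F\|\le\|Z\|$ and $\|\cU Z-F|_{2N}\|\le\delta\|Z\|$.

{\rm(d)} Let $V$ be a $2N$-array and $H$ a Laurent polynomial such that $V[t]=H[t]$ for $|t|\le3N/5$. Then
\[
\sum_{|t|\le2N/5}\big|(\cD V)[t]-H[t]\big|\le\delta\|V\|,\qquad\|\cD V\|\le\|H\|+\delta\|V\|.
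\]

{\rm(e)} Let $N$ and the norm of an array be at most $2^{O(b)}$. Then $\cU$ or $\cD$ can be applied to its values, with error of norm at most $\delta$, in $O(N\log b)$ operations on $O(b)$-bit numbers, or in $O(Nb\log b)$ bit operations. This requires a precomputation of $O(N\log N)$ operations, done once for each $N$.
\end{Pn}
\begin{proof}
Step 1. We construct a weight $w:\BZ/2N\BZ\to[0,1]$ such that
\begin{equation}\label{w}
w(t)+w(t+N)=1,\qquad w(t)\ge1-\delta\quad\mbox{for}\quad|t|\le2N/5.
\end{equation}
Consider
\[
w_q(\theta)=\int_\theta^\pi\sin^{2q+1}x\,dx\Big/\int_0^\pi\sin^{2q+1}x\,dx.
\]
This is an even trigonometric polynomial of degree $2q+1$, with values in $[0,1]$, and $w_q(\theta)+w_q(\theta+\pi)=1$. The denominator is at least $\int_0^\pi\sin^{2q+1}x\,|\cos x|\,dx=1/(q+1)$. Hence, for $|\theta|\le2\pi/5$,
\[
1-w_q(\theta)\le2(q+1)\sin^{2q+1}(2\pi/5)\le\delta,
\]
if $q$ is a suitable power of two with $q=O(b)$. For $N>q$ put $w(t)=w_q(\pi t/N)$. For $N\le q$ let $w$ be the indicator of $-N/2\le t<N/2$.

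Step 2. Define
\[
(\cU X)[t]=w(t)X[t\bmod N],\qquad(\cD V)[t]=w(t)V[t]+w(t+N)V[t+N].
\]
Then (a) follows from (\ref{w}). In (b), each coefficient $F[t]$ is split into the parts $w(t)F[t]$ and $(1-w(t))F[t]$, placed at $t$ and $t+N$. This gives the estimate.

By (\ref{w}) we have $w(t)\le\delta$ for $3N/5<|t|\le N$, and the corresponding elements of $\BZ/2N\BZ$ are distinct modulo $N$. So (c) holds with $F[t]=(\cU Z)[t]$ for $|t|\le3N/5$. The second inequality in (d) follows from $\|\cD V\|\le\sum_tw(t)|V[t]|$. The first follows from
\[
(\cD V)[t]-V[t]=(1-w(t))\big(V[t+N]-V[t]\big).
\]

Step 3. Put $\xi=e^{i\pi/N}$ and write $w(t)=\sum_lc_l\xi^{lt}$. The sum can be taken over $O(s)$ consecutive indices, where $s=\min\{N,q\}$, and $|c_l|\le1$. Multiplying the coefficients of a $2N$-array $V$ by $w(t)$ amounts to the convolution
\begin{equation}\label{conv}
V(\omega)\ \mapsto\ \sum_lc_lV(\xi^l\omega).
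\end{equation}
The array $\cD V$ is the restriction of (\ref{conv}) to the $N$-th roots of unity. The array $\cU X$ is (\ref{conv}) applied to the array equal to $2X$ at the $N$-th roots and to zero elsewhere.

To evaluate (\ref{conv}), cut the $2N$ values into pieces of length $s$, convolve each piece with $\{c_l\}$, and add the overlapping results. With the FFT, a piece costs $O(s\log s)$ operations. Alternatively, pack the piece and the kernel into integers with $O(sb)$ bits (Kronecker substitution). Then a piece costs $O(sb\log(sb))=O(sb\log b)$ bit operations. In either case $O(b)$ bits give the required accuracy.

For $N\le q$ the $c_l$ are found by one FFT. For $N>q$ they are found in $O(q)$ operations from the expansion of $\sin^{2q+1}x$, which gives
\[
w_q(\theta)=\frac12+\frac1{2A}\sum_{l=0}^q\frac{a_l\cos(2l+1)\theta}{2l+1},\qquad a_0=1,\quad a_{l+1}=-\frac{q-l}{q+l+2}\,a_l.
\]
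Here $A=\sum_la_l/(2l+1)\in[2/3,1]$.
\end{proof}

\section{Fundamental solution and Weyl functions: the direct problem}\label{SecDirect}
We describe the procedures for $n$ a power of two. Otherwise one uses the next power of two, adding identity factors in the direct problem and stopping after $k=n-1$ in the inverse problem.

For a dyadic interval $K\subset[0,n)$ of integers, let $|K|$ be its length, $K'$ and $K''$ its left and right halves, and $N_K=16|K|$. We write $X\approx X'$ when $X$ is a computed array with $\|X-X'\|\le\delta$. Nothing else is assumed about the errors. Starting from the intervals of length one, we compute $N_K$-arrays $X_K$ and $2N_K$-arrays $Y_K$ by
\begin{equation}\label{up}
X_{\{k\}}\approx B_k|_{16},\qquad Y_K\approx\cU X_K,\qquad X_K\approx Y_{K''}Y_{K'}.
\end{equation}

\begin{Pn}\label{PnUp}
Let $\Lambda\ge100n$ and $\delta\le\Lambda^{-10}$. Let $B_k$ be arbitrary $m\times m$ polynomials of degree at most one. If $\|T_{[s,t)}\|\le\Lambda$ for all $[s,t)\subset K$, then
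\[
\|X_K-T_K|_{N_K}\|\le\Lambda^5\delta,\qquad\|Y_K-T_K|_{2N_K}\|\le\Lambda^5\delta.
\]
\end{Pn}
\begin{proof}
Put $\mu=36\Lambda^2\delta$ and $\theta=2n\Lambda^2\mu$. Then $\theta\le0.72\Lambda^5\delta\le1$ and $\theta^2\le\delta$. By induction on $|K|$ we construct Laurent polynomials $F_K$, supported in $|t|\le3N_K/5$ and with $\|F_K\|\le\mu$, such that
\begin{align}
\|X_K-(T_K+E_K)|_{N_K}\|&\le\mu,\label{indX}\\
\|Y_K-(T_K+E_K+F_K)|_{2N_K}\|&\le4\Lambda\delta.\label{indY}
\end{align}
Here, for $K=[s,t)$,
\[
E_K=\sum_{K_1}T_{[t_1,t)}F_{K_1}T_{[s,s_1)},
\]
the sum being taken over the proper dyadic subintervals $K_1=[s_1,t_1)$ of $K$. There are at most $2n-2$ of them, so $\|E_K\|+\mu\le\theta$. Moreover, $T_K+E_K$ is supported in the set of indices of modulus at most
\begin{equation}\label{supp}
\frac35\cdot\frac{N_K}2+\frac{N_K}{16}<\frac25N_K.
\end{equation}

For $|K|=1$, (\ref{indX}) is part of (\ref{up}). Suppose that (\ref{indX}) holds for $K$, and let $Z$ be the difference in (\ref{indX}). By (\ref{supp}), Proposition \ref{filter}\,(b) applies to $T_K+E_K$. Proposition \ref{filter}\,(c), applied to $Z$, defines $F_K$. The left-hand side of (\ref{indY}) is then at most $2\delta(\Lambda+1)+\delta\mu+\delta\le4\Lambda\delta$.

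Now suppose that (\ref{indY}) holds for $K'$ and $K''$. By the definition of $E_K$,
\begin{multline*}
(T_{K''}+E_{K''}+F_{K''})(T_{K'}+E_{K'}+F_{K'})\\
=T_K+E_K+(E_{K''}+F_{K''})(E_{K'}+F_{K'}).
\end{multline*}
The last product has norm at most $\theta^2$, and each factor on the left has norm at most $2\Lambda$. So the left-hand side of (\ref{indX}) is at most
\[
\theta^2+2\cdot2\Lambda\cdot4\Lambda\delta+(4\Lambda\delta)^2+\delta\le\mu.
\]
This completes the induction. The proposition follows, since $\theta+4\Lambda\delta\le\Lambda^5\delta$.
\end{proof}

\begin{Tm}\label{direct}
The coefficients of the polynomial $T_n$ are computed in nearly FFT time in each of the following cases:

{\rm(i)} $B_k$ are arbitrary polynomials of degree at most one, and $|T_{[s,t)}|\le\kappa$ on $\BT$ for all $0\le s\le t\le n$;

{\rm(ii)} system (\ref{sys}) is skew-self-adjoint, with an arbitrary potential and $\kappa=2$;

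{\rm(iii)} system (\ref{sys}) is self-adjoint and $|T_n|\le\kappa$ on $\BT$.

\noindent In case {\rm(iii)} the first $n$ Taylor coefficients of the Weyl functions are computed in nearly FFT time as well.
\end{Tm}
\begin{proof}
(i) Take $\Lambda=200n\kappa$ and $\delta=\ve\Lambda^{-10}$. Run (\ref{up}) and apply one inverse FFT to $X_{[0,n)}$. Proposition \ref{PnUp} gives the accuracy. It also shows that all arrays have norm at most $2\Lambda$, so $O(b)$ bits suffice for each step of (\ref{up}). By Proposition \ref{filter}\,(e), an interval $K$ costs $O(|K|\log b)$ operations or $O(|K|b\log b)$ bit operations. The lengths of all dyadic intervals add up to $n(1+\log_2n)$. The precomputations and the last FFT take $O(n\log n)$ operations.

(ii) The factors $B_k$ are unitary on $\BT$, so (i) applies.

(iii) Take $\psi=0$ in (\ref{weyl}). By (\ref{expand}), (\ref{Jid}) and the maximum principle,
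\[
v^*v-u^*u\ge I_p,\qquad|u|,|v|\le\kappa\qquad(|z|\le1).
\]
Hence $|v^{-1}|\le1$ and $|\vp|^2\le1-\kappa^{-2}$. Let $G$ be the Taylor polynomial of $\col[\vp,I_p]$ of degree less than $n$. Then $\|G\|\le2n$, and $S(G)\ge\kappa^{-2}I$ by (\ref{Sphi}). By Propositions \ref{PnWeyl} and \ref{Schur}, the given system is the one produced by (\ref{rec}). Proposition \ref{PnCond}\,(ii) with $\wt g_l=g_l$ bounds all $T_{[s,t)}$ by $(n\kappa)^{O(1)}$, and (i) applies.

The coefficients of $u$ and $v$ are read off from those of $T_n$ by (\ref{Jid}). To divide the series we use a small circle, as in \cite{Sch}. Choose $r$ with $r^n=\ve/4$, using $\log_2n$ square roots. Evaluate $\vp=uv^{-1}$ at the points $r\omega$, $\omega^n=1$, by the FFT. Transform back and divide the $t$-th result by $r^t$. This gives $\sum_{s\ge0}\vp[t+sn]r^{sn}$, which differs from $\vp[t]$ by at most $\ve/2$. Other errors are magnified by at most $(n\kappa/\ve)^{O(1)}$, so $O(b)$ bits suffice.
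\end{proof}

\section{The inverse problem on the interval}
Let $H$ be a Laurent polynomial with $m$ rows and at most $m$ columns, supported in $[-n,n]$, and let $e\in\{0,1\}$. Going from long intervals to short ones, we compute $N_K$-arrays $V_K$ by
\begin{equation}\label{down}
V_{[0,n)}\approx H|_{16n},\qquad V_{K'}\approx\cD V_K,\qquad V_{K''}\approx\cD\big(z^{-e|K'|}Y_{K'}V_K\big).
\end{equation}
The arrays $Y_{K'}$ are given by (\ref{up}). Note that $V_{\{k\}}$ depends only on the factors $B_l$ with $l<k$.

\begin{Pn}\label{PnDown}
Let $\Lambda\ge100n$, $\delta\le\Lambda^{-10}$ and $\|H\|\le\Lambda$. Suppose that $\|T_{[s,t)}\|\le\Lambda$ for $0\le s\le t\le k$. Then $\|V_K\|\le2\Lambda^2$ for all $K\ni k$, and
\[
\big|V_{\{k\}}[0]-(T_kH)[ek]\big|\le\tfrac12\Lambda^{10}\delta.
\]
\end{Pn}
\begin{proof}
Let $[0,n)=K_0\supset K_1\supset\cdots\supset K_h=\{k\}$ be the dyadic intervals containing $k$, and let $s_a$ be the left end of $K_a$. Write $V_a$ and $N_a$ for $V_{K_a}$ and $N_{K_a}$, and put
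\[
A_a=z^{-e(s_{a+1}-s_a)}T_{[s_a,s_{a+1})},\qquad\nu=\Lambda^8\delta.
\]
Thus $A_a=I_m$ when $K_{a+1}$ is a left half. Every product $A_a\cdots A_l$ has norm at most $\Lambda$. By induction on $a$ we construct Laurent polynomials $F_a$ with $\|F_a\|\le\nu$ such that, for
\[
H_0=H+F_0,\qquad H_{a+1}=A_aH_a+F_{a+1},
\]
we have
\begin{equation}\label{indV}
V_a[t]=H_a[t]\quad\mbox{for}\quad|t|\le2N_a/5,\qquad\|V_a\|\le2\Lambda^2.
\end{equation}
For $a=0$ this follows from (\ref{down}). Assume (\ref{indV}), and put $N=N_{a+1}=N_a/2$. The polynomial $A_a$ is supported in $|t|\le N/16$, and $3N/5+N/16<2N_a/5$. Therefore the $2N$-array $A_aV_a$ satisfies
\[
(A_aV_a)[t]=(A_aH_a)[t]\quad\mbox{for}\quad|t|\le3N/5,\qquad\|A_aV_a\|\le2\Lambda^3.
\]
By Propositions \ref{PnUp} and \ref{filter}\,(a),
\[
\|V_{a+1}-\cD(A_aV_a)\|\le2\Lambda^7\delta+\delta.
\]
Define $F_{a+1}[t]=V_{a+1}[t]-(A_aH_a)[t]$ for $|t|\le2N/5$, and $F_{a+1}[t]=0$ otherwise. Proposition \ref{filter}\,(d) gives
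\[
\|F_{a+1}\|\le(2\Lambda^7+1+2\Lambda^3)\delta\le\nu,\qquad\|V_{a+1}\|\le\|A_aH_a\|+\nu.
\]
Since
\[
A_aH_a=A_a\cdots A_0H+\sum_{l\le a}A_a\cdots A_lF_l,
\]
we have $\|A_aH_a\|\le\Lambda^2+n\Lambda\nu\le\Lambda^2+1$. So (\ref{indV}) holds for $a+1$. Finally, $A_{h-1}\cdots A_0=z^{-ek}T_k$, and hence
\[
\|H_h-z^{-ek}T_kH\|\le(h+1)\Lambda\nu\le\tfrac12\Lambda^{10}\delta.\qedhere
\]
\end{proof}

\begin{Tm}\label{inverse}
Let $G$ satisfy (\ref{cond}), in either the self-adjoint or the skew-self-adjoint case. Then the matrices $g_k$, $d_k$ and the potential $C_k$ $(0\le k<n)$ which solve the inverse problem are computed in nearly FFT time.

Moreover, the computed matrices $\wt g_k$ define admissible projections $Q(\wt g_k)$, which solve exactly the inverse problem for some $G'$ with $\|G'-G\|\le\ve$.
\end{Tm}
\begin{proof}
Step 1. Take $\Lambda$ from Proposition \ref{PnCond}, and put $\delta=\ve\Lambda^{-20}$, $H=G$, $e=1$. Compute $V_{[0,n)}$ by the FFT, and process the interval $[0,n)$ by the following recursive rule.

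If $K=\{k\}$, let $\wt g_k$ be the mean of the sixteen values of $V_K$, computed with error at most $\delta$. Form $X_K\approx\wt B_k|_{16}$, where $\wt B_k$ corresponds to $Q(\wt g_k)$, and then $Y_K$.

If $|K|>1$, compute $V_{K'}$ by (\ref{down}) and process $K'$. This provides $Y_{K'}$. Next compute $V_{K''}$ by (\ref{down}) and process $K''$. Finally compute $X_K$ and $Y_K$ by (\ref{up}).

Step 2. We prove by induction that the procedure does not break down and that
\begin{equation}\label{indg}
|r_k|\le\Lambda^{10}\delta,\qquad|\wt g_k-g_k|\le\Lambda^{14}\delta,\qquad\mbox{where}\quad r_k=\wt g_k-(\wt T_kG)[k].
\end{equation}
Suppose that (\ref{indg}) holds for all indices less than $k$. Since $\Lambda^{14}\delta\le\Lambda^{-1}$, Proposition \ref{PnCond}\,(ii) applies. The projections $Q(\wt g_l)$, $l<k$, are well defined and can be evaluated with $O(b)$ bits, and $\|\wt T_{[s,t)}\|\le\Lambda$ for $t\le k$. Proposition \ref{PnDown} holds for arbitrary factors and errors, so we may apply it to the factors $\wt B_l$. It gives the first inequality in (\ref{indg}).

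Now take $G'$ from Proposition \ref{PnBack}. We have $\|G'-G\|\le n\Lambda^{12}\delta\le\Lambda^{-1}$, so $S(G')>0$ by Proposition \ref{PnCond}\,(i). As $\wt T_kG'=O(z^k)$, the uniqueness in Proposition \ref{Schur} shows that $T_k'=\wt T_k$. Thus
\[
g_k'=(\wt T_kG')[k]=(\wt T_kG)[k]=\wt g_k-r_k.
\]
Proposition \ref{PnCond}\,(i) now yields
\[
|\wt g_k-g_k|\le|r_k|+\Lambda\|G'-G\|\le(\Lambda^{10}+n\Lambda^{13})\delta\le\Lambda^{14}\delta,
\]
and (\ref{indg}) is proved.

Step 3. By (\ref{indg}) and Proposition \ref{PnCond}\,(ii), the errors in $g_k$, $d_k$ and $C_k=j(I_m-2Q_k)$ are at most $3\Lambda^{15}\delta<\ve$. Proposition \ref{PnBack} with $k=n$ gives the last assertion of the theorem.

All arrays have norm $\Lambda^{O(1)}$ by Propositions \ref{PnUp} and \ref{PnDown}, and $\log(\Lambda/\delta)=O(b)$. Each interval $K$ requires a bounded number of pointwise products and of applications of $\cU$ and $\cD$ to arrays of length $O(|K|)$. The operations are therefore counted as in Theorem \ref{direct}.
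\end{proof}

If the error is measured on the Weyl function, the condition number disappears.

\begin{Cy}\label{backward}
Let $\vp$ be any holomorphic contractive $(m-p)\times p$ matrix function in the unit disk, given by $\vp[0],\ldots,\vp[n-1]$. In
\[
O\big(n\log n\,\log\log(n/\ve)\big)
\]
operations on $O(\log(n/\ve))$-bit numbers one can find a self-adjoint system (\ref{sys}) whose Weyl functions $\wt\vp$ satisfy $|\wt\vp[t]-\vp[t]|\le\ve$ for all $t<n$.
\end{Cy}
\begin{proof}
Let $u_0$ be the Taylor polynomial of $(1-\ve/2)\vp$ of degree less than $n$, and $G=\col[u_0,I_p]$. Then $\|u_0\|\le n$, and (\ref{Sphi}) shows that (\ref{cond}) holds with $\kappa=2n/\ve$. Apply Theorem \ref{inverse} with accuracy $\ve_1=\ve/(8n)$, and write $G'=\col[u,v]$. We have $\|v^{-1}\|\le2$ and
\[
\|uv^{-1}-u_0\|\le2\|u-u_0v\|\le2(1+n)\ve_1\le\ve/2.
\]
By Proposition \ref{PnWeyl}, $\wt\vp=uv^{-1}+O(z^n)$.
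\end{proof}

\begin{Rk}
The factor $\log b$ comes only from the short convolutions (\ref{conv}). In exact arithmetic, the transform of \cite{OAI} lowers it to $(\log b)^{1-10^{-13}}$. We do not know whether it can be removed.
\end{Rk}

\section{Toeplitz matrices and nonlinear Fourier transforms}\label{Toepl}
Let $S=\{s_{l-k}\}_{k,l=0}^{n-1}>0$ be a Toeplitz matrix with $p\times p$ blocks. Take $m=2p$, $J=\diag\{-I_p,I_p\}$ and
\begin{equation}\label{GT}
G=\frac1{\sqrt2}\col[I_p-\alpha,\ I_p+\alpha],\qquad\alpha(z)=\frac{s_0}2+\sum_{t=1}^{n-1}s_tz^t.
\end{equation}
Then $G(\zeta)^*JG(z)=\alpha(\zeta)^*+\alpha(z)$, so $S(G)=S$. If $S$ is the covariance matrix of a stationary sequence $x$, the pivots $d_k$ are the covariances of the prediction errors, and the blocks of $\Delta\cL^{-*}x$ are these errors (the innovations). Here $\cL^{-*}=(\cL^*)^{-1}$.

\begin{Tm}
Let $\kappa^{-1}I\le S\le\kappa I$, and let $x=\col[x_0,\ldots,x_{n-1}]$ with $x_l\in\mathbb C^p$ and $|x|\le1$. Then all pivots $d_k$ of $S$ and all blocks $y_k$ of $y=\Delta\cL^{-*}x$ are computed in nearly FFT time.
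\end{Tm}
\begin{proof}
Since $\|G\|\le1+n\kappa$, Theorem \ref{inverse} gives $d_k$, $g_k$ and $B_k$ with any accuracy $2^{-O(b)}$. Put $\Omega=2^{-1/2}[I_p\ \ I_p]$. Then $\Omega G=I_p$, so the blocks of $\Omega\Pi(\omega)$ are $\omega^{-l}I_p$. Multiply the second relation in (\ref{fact}) by $\Omega$ and take adjoints, using (\ref{Jid}). We get
\[
g_k^*JT_k(\omega)J\Omega^*=\sum_l(\Delta\cL^{-*})_{kl}\,\omega^l\qquad(\omega\in\BT).
\]
Hence $y_k=g_k^*J(T_kH)[0]$ for $H=J\Omega^*\sum_lx_lz^{-l}$. All these values are found by (\ref{up}) and (\ref{down}) with $e=0$, at the same cost as before. Propositions \ref{PnCond} and \ref{PnDown} give the accuracy.
\end{proof}
The determinant of the $k$-th leading section of $S$ is $\prod_{l<k}\det d_l$, and the quadratic form of its inverse at $x$ is $\sum_{l<k}y_l^*d_l^{-1}y_l$. So the theorem supplies the Gaussian likelihoods of all initial segments of $x$ at once.

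Now let $m=2$, $p=1$, $\sigma=\pm1$ and $J=\diag\{-\sigma,1\}$. For numbers $\rho_k$ with $1-\sigma|\rho_k|^2>0$, the \emph{nonlinear Fourier transform} is the pair of polynomials
\begin{equation}\label{nlft}
\begin{bmatrix}u\\v\end{bmatrix}=\prod_{k=0}^{n-1}\frac1{\sqrt{1-\sigma|\rho_k|^2}}\begin{bmatrix}1&\rho_kz^k\\ \sigma\ov{\rho_k}z^{-k}&1\end{bmatrix}\cdot\begin{bmatrix}0\\1\end{bmatrix},
\end{equation}
with $k$ increasing from left to right. They have degree less than $n$, and $v(0)>0$. The signs $\sigma=1$ and $\sigma=-1$ correspond to $SU(1,1)$ and $SU(2)$. The associated Szeg\H{o} recurrence is
\[
\Sigma_{k+1}=\diag\{1,z\}R_k\Sigma_k,\quad\Sigma_0=I_2,\quad R_k=\frac1{\sqrt{1-\sigma|\rho_k|^2}}\begin{bmatrix}1&-\rho_k\\-\sigma\ov{\rho_k}&1\end{bmatrix}.
\]
With $e_2=\col[0,1]$, the right-hand side of (\ref{nlft}) equals $z^n\Sigma_n^{-1}e_2$.

For any $G=\col[u,v]$, the \emph{Schur parameters} are defined successively by
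\[
\rho_k=u_k(0)/v_k(0),\qquad\col[u_k,v_k]=z^{-k}\Sigma_kG.
\]
For $\sigma=1$ this is the classical Schur algorithm for $u/v$. For the pair (\ref{nlft}) it returns the original sequence. For the data (\ref{GT}) with $s_0=2$, the numbers $-\rho_1,-\rho_2,\ldots$ are the Verblunsky coefficients of the moment sequence, by Geronimus' theorem.

\begin{Tm}\label{NLFT}
{\rm(i)} If $G=\col[u,v]$ satisfies (\ref{cond}) and $v(0)\ge\kappa^{-1}$, then its first $n$ Schur parameters are computed in nearly FFT time.

{\rm(ii)} For $\sigma=1$, the transform (\ref{nlft}) and its inverse are computed in nearly FFT time, provided that $|v|\le\kappa$ on $\BT$.

{\rm(iii)} For $\sigma=-1$, the transform (\ref{nlft}) is computed in nearly FFT time whenever $|\rho_k|\le\kappa$. So is its inverse, provided that $|v|\ge\kappa^{-1}$ in the closed unit disk.
\end{Tm}
\begin{proof}
The matrices $M_k=R_{k-1}\cdots R_0$ satisfy $M_k^*JM_k=J$ and $\det M_k=1$. Put $Q_k=M_{k+1}^{-1}e_2e_2^*M_{k+1}=Q(M_{k+1}^{-1}e_2)$. Induction shows that $\Sigma_k=M_kT_k$.

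(i) Suppose that $\rho_0,\ldots,\rho_{k-1}$ are defined and $v_k(0)>0$. Then $T_kG=O(z^k)$. By the uniqueness in Proposition \ref{Schur}, $\col[u_k(0),v_k(0)]=M_kg_k$. Hence $v_k(0)^2(1-\sigma|\rho_k|^2)=d_k>0$, the matrix $R_k$ is defined, and
\[
M_{k+1}g_k=\sqrt{d_k}\,e_2,\qquad v_{k+1}(0)=\sqrt{d_k}.
\]
So all $n$ parameters are defined. For $k\ge1$ we obtain
\[
\det[g_k\ \ g_{k-1}]=\det[M_kg_k\ \ M_kg_{k-1}]=u_k(0)\sqrt{d_{k-1}}=\rho_kd_{k-1}.
\]
Together with $\rho_0=u(0)/v(0)$ and $d_k\ge\kappa^{-1}$, this reduces (i) to Theorem \ref{inverse}.

In the rest of the proof, $\mathbf u$ and $\mathbf v$ are the upper triangular Toeplitz matrices of $u$ and $v$, so that $S(G)=\mathbf v^*\mathbf v-\sigma\mathbf u^*\mathbf u$.

(ii) Since $\diag\{z,1\}^*J\diag\{z,1\}\ge J$ for $|z|\le1$, we have $|v|^2-|u|^2\ge1$ in the disk. Thus $|\mathbf v^{-1}|\le1$ and $|\mathbf u\mathbf v^{-1}|^2\le1-\kappa^{-2}$, which gives $S(G)\ge\kappa^{-2}I$. Also $\|G\|\le2n\kappa$ and $v(0)\ge1$. The statement on the inverse follows from (i).

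By Proposition \ref{PnCond}, all $T_{[s,t)}$, and in particular all $Q_k$, are bounded by $(n\kappa)^{O(1)}$. Both rows of $M_{k+1}$ have squared length $|Q_k|$. So the partial products $M_tT_{[s,t)}M_s^{-1}$ of the Szeg\H{o} recurrence are bounded by $(n\kappa)^{O(1)}$ too. Theorem \ref{direct}\,(i) gives $\Sigma_n$, and $\Sigma_n^{-1}=J\Sigma_n^\sharp J$ gives $u$ and $v$.

(iii) The factors of $\Sigma_n$ are unitary on $\BT$, so Theorem \ref{direct}\,(i) applies. For the inverse, use (i) with $\|G\|\le n$ and $S(G)\ge\mathbf v^*\mathbf v\ge\kappa^{-2}I$.
\end{proof}

In quantum signal processing only $u$ is given, with $|u|\le1-\eta$ on $\BT$ for some $0<\eta<1$. Let $v$ be the Fej\'er--Riesz factor of $1-|u|^2$, with $v(0)>0$ and no zeros in the closed disk. Then $(u,v)$ is the transform (\ref{nlft}), with $\sigma=-1$, of a unique sequence $\rho_0,\ldots,\rho_{n-1}$, and the phase factors are read off from this sequence \cite[Sections 2, 3]{NSYL}. The following corollary includes the computation of $v$. That step is a variant of the Weiss algorithm of \cite{ALMTW}, with Proposition \ref{filter} in place of long Fourier transforms.

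\begin{Cy}
Put $b=\lceil\log_2(n/(\eta\ve))\rceil+1$. The numbers $\rho_k$ can be computed from $u$ with error $\ve$ in $O(n\eta^{-1}b\log b)$ operations on $O(b)$-bit numbers. For fixed $\eta$ and $\ve\ge n^{-O(1)}$ this is $O(n\log n\log\log n)$.
\end{Cy}
\begin{proof}
We have $|v|\ge\sqrt\eta$ in the disk. By Theorem \ref{NLFT}\,(iii), it suffices to find $v$ with any prescribed accuracy $2^{-O(b)}$. We may pad $u$ so that $n$ is a power of two.

Put $\chi=1-uu^\sharp=vv^\sharp$. In the annulus $|\log|z||\le\eta/n$ we have $|uu^\sharp|\le(1-\eta)^2e^\eta\le1-\eta$, so $|\chi|\ge\eta$. Also $\|\chi\|\le2n$. Hence the function $f=z\chi'/\chi$ satisfies
\[
|f[t]|\le6n^2\eta^{-1}e^{-\eta|t|/n},\qquad\log\frac{v(z)}{v(0)}=\sum_{t\ge1}\frac{f[t]}tz^t.
\]
Fix $\delta=2^{-Cb}$ with a large constant $C$. Choose a power of two $N\ge16n$, $N=O(nb/\eta)$, such that $\sum_{|t|>N/2-1}|f[t]|\le\delta$. Compute $\chi|_{16n}$ and $(z\chi')|_{16n}$ by the FFT. Apply $\cU$ repeatedly up to the size $N$, and divide pointwise. Then apply $\cD$ repeatedly down to the size $16n$, and perform one inverse FFT. This takes $O(N\log b)$ operations. By Proposition \ref{filter}\,(a), (b), (d), it gives $f[1],\ldots,f[2n]$ with error $(N/\eta)^{O(1)}\delta$.

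Choose $r$ with $r^{2n}=\delta$. The first $2n$ terms of the series give $\log(v/v(0))$ at the points $r\omega$, $\omega^n=1$, with an error of the same form. The exponentials are evaluated in $O(b)$ operations each, by scaling, the Taylor series and repeated squaring. Here we use $|v/v(0)|\le\eta^{-1/2}$. An inverse FFT and division by $r^t$ then give the coefficients of $v/v(0)$ with error $(N/\eta)^{O(1)}\delta^{1/2}$. Finally, $v(0)$ is found from $\sum|v[t]|^2=1-\sum|u[t]|^2\ge\eta$. For large $C$ the accuracy is sufficient.
\end{proof}

\end{document}
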